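\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\ra}{\rightarrow}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\diag}{\operatorname{diag}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Brill-Noether loci of arbitrary rank]{Emptiness of Brill-Noether loci of arbitrary rank on a general curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

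\begin{abstract}
Let $C$ be a very general complex curve of genus $g\ge2$. We show that a semistable bundle on $C$ of any rank $n$ and of slope at most $g-1$ has at most $ng\,e^{-c\sqrt{\log g}}$ independent sections, where $c>0$ is an absolute constant. Hence the Brill-Noether map of $C$, rescaled by the genus, converges to the region given by the Riemann-Roch theorem. This is false for Petri curves. The proof uses the Hardy space of the disc to obtain ramified coverings under which every semistable bundle of slope $g-1$ has an almost semistable direct image.
\end{abstract}
\maketitle

\section{Introduction}

Let $C$ be a smooth projective curve of genus $g\ge2$ over $\CC$, and let $M(n,d)$ denote the moduli space of stable bundles on $C$ of rank $n$ and degree $d$. The basic problem of higher rank Brill-Noether theory is to decide, for a general curve, which of the loci
$$
B(n,d,k):=\{E\in M(n,d)\;|\;h^0(E)\ge k\}
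$$
are non-empty. The points $(\frac dn,\frac kn)$ given by the non-empty loci form the \emph{Brill-Noether map} of $C$. The amount by which this map exceeds the region forced by Riemann-Roch is controlled by the single number
$$
b(C):=\sup\left\{\frac{h^0(E)}{\rk E}\;\Big|\;E\text{ semistable of slope }g-1\right\}
$$
(see Lemma \ref{lemred}). We write $b(g)$ for its value on a very general curve.

Line bundles show that $b(g)\ge\lfloor\sqrt g\rfloor$, and the expected dimension of $B(n,d,k)$ suggests the order of magnitude $\sqrt g$ in every rank. For rank 2 and canonical determinant this order is correct. There the conjecture of Bertram-Feinberg \cite{bf} and Mukai \cite{m} predicts non-emptiness exactly when $\frac{k(k+1)}2\le3g-3$; the necessity of this condition is due to Teixidor \cite{t}, and existence with $k$ about $2\sqrt g$ is proved on all Petri curves by Lange, Newstead and Park \cite{lnp}.

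For arbitrary rank the published upper bounds are of a different order. Clifford's theorem \cite[Theorem 2.1]{bgn} gives
\begin{equation}\label{clifford}
b(C)\le\frac{g+1}2 .
\end{equation}
Mercat's conjecture, proved for general curves in rank 2 by Bakker and Farkas \cite{bafa}, would replace the right hand side by roughly $\frac g4$. The best published estimate that we know of is
$$
b(g)\le\frac g4+1+\frac1g,
$$
which Feyzbakhsh and Li \cite[Theorem 1.1]{fl} obtain by wall-crossing for curves on K3 surfaces of Picard number one. The coefficient $\frac14$ cannot be lowered on these curves, because of the restricted Lazarsfeld-Mukai bundles of rank 2 (see \cite{v,fl}). Bounds of this kind, valid in all ranks at once, have recently been used to construct stability conditions \cite{fklr,fn} and to prove cases of Butler's conjecture \cite{fno}.

We show that $b(g)/g$ tends to zero, and does so faster than any negative power of $\log g$. Our main result is\\

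\noindent
{\bf Theorem \ref{main}.} {\it There is an absolute constant $c>0$ with the following property. If $C$ is a very general curve of genus $g\ge2$, then every semistable bundle $E$ on $C$, of any rank $n$ and degree $d$, satisfies
$$
h^0(E)\le\max\{0,\,d-n(g-1)\}+ng\,e^{-c\sqrt{\log g}}.
$$}

This determines the limiting shape of the Brill-Noether map as $g\ra\infty$ (Corollary \ref{cormap}). A general hyperplane section of a K3 surface of Picard number one is a Petri curve \cite{l}, so the Petri property is not enough for the conclusion. We do not reach the order $\sqrt g$, or any bound of the form $g^{1-c}$ (see Remark \ref{remlimit}).

The idea of the proof is to compare different genera. Suppose that $F:C\ra Y$ is a ramified covering with $g(C)-1=2\deg F\cdot(g(Y)-1)$. If $F_*$ preserved semistability, we would have $b(C)\le\deg F\cdot b(Y)$, so the ratio of $b$ to $g-1$ would be at most half as large for $C$ as for $Y$. Direct images of \emph{general} bundles are the subject of a conjecture of Beauville \cite{b}, proved for general coverings by Coskun, Larson and Vogt \cite{clv}. However, bundles with many sections are not general, and $F_*$ never preserves semistability of all bundles. We find coverings for which it almost does.\\

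\noindent
{\bf Theorem \ref{thmcover}.} {\it There is an absolute constant $A_0$ such that, for every $0<\epsilon\le\frac12$, there exists a positive integer $N\le\epsilon^{-A_0}$ with the following property. For every positive integer $m\equiv1\bmod N$, a very general curve $Y$ of genus $m+1$ has a covering $F:C\ra Y$ of degree $2N$, with $C$ of genus $g=4Nm+1$, such that
$$
\chi(W)\le\epsilon\,(g-1)\rk E
$$
for every semistable bundle $E$ of slope $g-1$ on $C$ and every subsheaf $W\subset F_*E$.}\\

It is essential here that $N$ is polynomial in $\epsilon^{-1}$ and independent of the rank. After some preliminaries in Section 2, we fix a double covering of a curve of genus 2. In Section 3 we write down a flat metric on the direct image of the infinite-dimensional flat bundle defined by the regular representation, twisted by a theta characteristic. In Section 4 we transfer this metric, with an exponentially small error, to all unitary representations whose character vanishes on short geodesics. The two theorems are deduced in Sections 5 and 6. The comparison of coverings having no short geodesics with the universal covering is familiar from limit multiplicity problems \cite{dw,sx}, and the construction of such coverings by congruence conditions is standard (compare \cite{bs}).

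Curves are smooth, projective and connected unless stated otherwise, and $K$ denotes the canonical bundle. A property holds for a \emph{very general} point of a variety if it holds outside a countable union of proper closed subsets. The letters $A$ and $c$ stand for positive constants, respectively large and small, which may change from line to line.

\section{Preliminaries}

For a vector bundle $V$ on a curve, put
$$
\delta(V):=\max\{\chi(W)\;|\;W\subset V\text{ a subsheaf}\}.
$$
Then $0\le\delta(V)\le h^0(V)$, and the maximum is attained only by subbundles. If $V$ is semistable, then $\delta(V)=\max\{0,\chi(V)\}$, and a bundle with $\chi(V)=0$ is semistable if and only if $\delta(V)=0$. Moreover $\delta$ is subadditive in exact sequences, and $\delta(V)\le\delta(\pi_*V)$ for any finite morphism of curves $\pi$.

\begin{lem}\label{lemred}
For every vector bundle $V$ on $C$,
$$
h^0(V)\le\delta(V)+b(C)\rk V.
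$$
\end{lem}

\begin{proof}
Suppose first that $\delta(V)=0$. If $\chi(V)=0$, we use the definition of $b(C)$. If $\chi(V)<0$, it is enough by induction to find a bundle $V'\supset V$ with $V'/V$ of length 1 and $\delta(V')=0$. Since $\chi(W_1+W_2)=\chi(W_1)+\chi(W_2)-\chi(W_1\cap W_2)$, there is a largest subsheaf $W_0\subset V$ with $\chi(W_0)=0$. It is a subbundle different from $V$. Choose $p\in C$ and let $V\subset V'\subset V(p)$ be defined by a line in the fibre at $p$ which does not lie in $W_0$. Then $W_0$ is saturated in $V'$. If $W'\subset V'$ had $\chi(W')>0$, then $\chi(W'\cap V)=0$, so $W'\cap V\subset W_0$. This gives $W'\subset W_0\subset V$, a contradiction.

In general, choose a subbundle $W$ with $\chi(W)=\delta(V)$. By maximality, $\delta(V/W)=0$ and every quotient of $W$ has $\chi\ge0$. The latter implies $\delta(K\otimes W^\vee)=0$. Now apply the first case to the inequality
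$$
h^0(V)\le\chi(W)+h^0(K\otimes W^\vee)+h^0(V/W).\qedhere
$$
\end{proof}

\begin{lem}\label{lemclosed}
Let $\cC\ra S$ be a flat projective family of integral, possibly singular, curves over a variety $S$, and let $n,k$ be positive integers.

{\rm(i)} The set of $s\in S$ for which $C_s$ carries a semistable torsion-free sheaf $E$ of rank $n$ with $\chi(E)=0$ and $h^0(E)\ge k$ is closed.

{\rm(ii)} If $F:\cC\ra\cY$ is a finite morphism of families of smooth curves over $S$, the same holds with $h^0(E)\ge k$ replaced by $\delta(F_{s*}E)\ge k$.
\end{lem}

\begin{proof}
By \cite[Theorem 1.21]{s}, the semistable sheaves in question are parametrized by an open subset $R$ of a relative Quot scheme, which has a good quotient projective over $S$. Each condition defines an invariant subset of $R$. This subset is closed, in case (i) by semicontinuity and in case (ii) by properness of the Quot schemes of $F_*E$. (We may require $\chi(W)=k$ exactly, so only finitely many Hilbert polynomials occur.) Its image in the quotient, and hence in $S$, is therefore closed.
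\end{proof}

By (i), a pair $(n,k)$ which occurs on a very general curve of genus $g$ occurs on every curve of genus $g$. So $b(C)$ takes a constant value $b(g)$ for very general $C$, and $b(g)\le b(C)$ for all $C$.

\begin{lem}\label{lemstep}
For all $g\ge2$, we have $b(g+1)\le b(g)+2$.
\end{lem}

\begin{proof}
Let $C$ be very general of genus $g$ and let $\nu:C\ra C'$ identify two points $p$ and $q$. Suppose that $(n,k)$ occurs on every smooth curve of genus $g+1$. Applying Lemma \ref{lemclosed}(i) to a smoothing of $C'$, we get a semistable torsion-free sheaf $E$ on $C'$ of rank $n$ with $\chi(E)=0$ and $h^0(E)\ge k$. Let $V$ be $\nu^*E$ modulo torsion. Then
$$
\nu_*(V(-p-q))\subset E\subset\nu_*V,
$$
so $\delta(V(-p-q))=0$. By Lemma \ref{lemred}, $k\le h^0(V)\le nb(g)+2n$.
\end{proof}

We now fix, for the rest of the paper, a curve $Y_0$ of genus 2 and a double covering
$$
f:C_0\ra Y_0
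$$
branched at 4 points, so that $C_0$ has genus 5. All constants $A$ and $c$ depend only on $f$ and on auxiliary choices made once and for all. Write $C_0=\Gamma\backslash\DD$ and $Y_0=\Pi\backslash\DD$, where $\DD$ is the unit disc. Lift $f$ to a map $\varphi:\DD\ra\DD$, equivariant for $f_*:\Gamma\ra\Pi$. We may assume that $0$ is a regular value of $\varphi$. Since $f$ is ramified of prime degree, $f_*$ is surjective. Let $\Lambda$ be its kernel. The map $\Lambda\backslash\DD\ra\DD$ induced by $\varphi$ is the pull-back of $f$, and so is proper of degree 2.

Choose a lifting of $\Gamma$ to a subgroup of $SU(1,1)$. For $\gamma=\left(\begin{smallmatrix}u&v\\\bar v&\bar u\end{smallmatrix}\right)$ put $j(\gamma,x)=\bar vx+\bar u$. Then $j(\gamma\gamma',x)=j(\gamma,\gamma'x)j(\gamma',x)$, the derivative of $\gamma$ is $j(\gamma,x)^{-2}$, and the Szeg\H o kernel $S(x,y)=(1-x\bar y)^{-1}$ satisfies
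\begin{equation}\label{szego}
S(\gamma x,\gamma y)=j(\gamma,x)\overline{j(\gamma,y)}\,S(x,y).
\end{equation}
For a representation $\rho:\Gamma\ra U(n)$, let $E_\rho$ be the bundle on $C_0$ whose local sections are the holomorphic functions $s$ with values in $\CC^n$ such that
$$
s(\gamma x)=j(\gamma,x)\rho(\gamma)s(x).
$$
This is the flat bundle of $\rho$ tensored with a fixed theta characteristic $\kappa$. In particular $\chi(E_\rho)=0$.

We end the section with the three analytic results that we need. Let $|\gamma|$ be the distance from $0$ to $\gamma0$ in the metric of curvature $-1$. This length is comparable to the word length on $\Gamma$. Let $\Gamma$ act on $\ell^2(\Gamma)$ by left translation and let $\cA$ be the closure of $\CC[\Gamma]$ in the operator norm $\|\cdot\|$. An element $\sum a_\gamma\gamma$ of $\CC[\Gamma]$, or a matrix of such elements, has \emph{radius} $\le r$ if $a_\gamma=0$ for $|\gamma|>r$. Finally, $H^2$ is the Hardy space of $\DD$; its reproducing kernel is $S$.

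\begin{prop}[Brooks \cite{br}; see also \cite{ds}]\label{brooks}
A normal subgroup of $\Gamma$ with non-amenable quotient has critical exponent less than $1$. In particular, since $\Pi$ is non-amenable,
$$
\#\{\lambda\in\Lambda\;|\;|\lambda|\le r\}\le Ae^{(1-c)r}.
$$
\end{prop}

\begin{prop}[Jolissaint \cite{j}, de la Harpe \cite{h}]\label{rd}
If $a=\sum a_\gamma\gamma\in\CC[\Gamma]$ has radius $\le r$, then
$$
\|a\|\le A(1+r)^A\Big(\sum|a_\gamma|^2\Big)^{1/2}.
$$
\end{prop}

\begin{prop}[Shapiro-Shields \cite{ss}]\label{interp}
Let $B$ be a Blaschke product with zeros $p_i$ such that $\inf_i(1-|p_i|^2)|B'(p_i)|>0$. Then $\xi\mapsto\big((1-|p_i|^2)^{1/2}\xi(p_i)\big)_i$ maps $H^2$ onto $\ell^2$.
\end{prop}

\section{A Poincar\'e series}

We call a bounded function $a$ from a set $Z$ to matrices over $\cA$ \emph{tame} if there are constants $A,c>0$ and, for each integer $r\ge0$, a function $a_r$ with values of radius $\le r$ such that
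$$
\sup_Z\|a-a_r\|\le Ae^{-cr}.
$$
We refer to the $a_r$ as \emph{approximants}. Sums, products and adjoints of tame functions are clearly tame.

\begin{lem}\label{lemtame}
If $a$ is tame and self-adjoint and $a\ge c$ on $Z$ for some $c>0$, then $a^{-1/2}$ is tame.
\end{lem}

\begin{proof}
After rescaling, $a=1-v$ with $v$ tame and $\sup\|v\|<1$. For $r_0\ge1$ write $v=\sum_{r\ge r_0}w_r$, where $w_{r_0}=v_{r_0}$ and $w_r=v_r-v_{r-1}$ for $r>r_0$. Taking first $r_0$ large and then $\sigma>0$ small, we obtain
$$
\theta:=\sum_{r\ge r_0}e^{\sigma r}\sup\|w_r\|<1.
$$
The coefficients of the power series $(1-v)^{-1/2}$ lie in $[0,1]$. Expand this series in monomials $w_{r_1}\cdots w_{r_k}$. Those with $r_1+\dots+r_k\le r$ form a finite sum of radius $\le r$. The others have total norm at most $e^{-\sigma r}(1-\theta)^{-1}$.
\end{proof}

For $x,y\in\DD$ define
\begin{equation}\label{poincare}
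P(x,y):=\sum_{\lambda\in\Lambda}j(\lambda,x)^{-1}S(\lambda x,y)\,\lambda^{-1},
\end{equation}
the terms being taken in order of increasing $|\lambda|$.

\begin{lem}\label{lemconv}
The series converges in $\cA$, and $P$ is tame on compact subsets of $\DD\times\DD$, with the partial sums as approximants. If $\gamma_1,\gamma_2\in\Gamma$ have the same image in $\Pi$, then
\begin{equation}\label{equiv}
P(\gamma_1x,\gamma_2y)=j(\gamma_1,x)\overline{j(\gamma_2,y)}\;\gamma_1P(x,y)\gamma_2^{-1}.
\end{equation}
\end{lem}

\begin{proof}
We have $|j(\lambda,x)|\ge(1-|x|)\cosh\frac{|\lambda|}2$ and $|S(\lambda x,y)|\le(1-|y|)^{-1}$. So, on a compact set, the coefficient of $\lambda^{-1}$ is $O(e^{-|\lambda|/2})$. By Proposition \ref{brooks}, the coefficients with $r<|\lambda|\le r+1$ have $\ell^2$-norm $O(e^{-cr})$. By Proposition \ref{rd}, the same holds, with a smaller $c$, for the operator norm of any sum of the corresponding terms. This proves the first assertion.

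An element of $\cA$ is determined by its coefficients, so \eqref{equiv} can be checked term by term. Substitute $\lambda=\gamma_2\mu\gamma_1^{-1}$ with $\mu\in\Lambda$ on the left hand side. The formula then follows from \eqref{szego} and
$$
j(\lambda,\gamma_1x)\,j(\gamma_1,x)=j(\gamma_2,\mu x)\,j(\mu,x).\qedhere
$$
\end{proof}

As a representation of $\Lambda$, the space $\ell^2(\Gamma)$ is a sum of copies of $\ell^2(\Lambda)$. We may therefore regard the closure of $\CC[\Lambda]$ in $\cA$ as an algebra of operators on $\ell^2(\Lambda)$. Denote the standard basis of $\ell^2(\Lambda)$ by $[\lambda]$ and put
$$
\ev_x(\xi):=\sum_{\lambda\in\Lambda}j(\lambda,x)^{-1}\xi(\lambda x)\,[\lambda^{-1}]\qquad(x\in\DD,\ \xi\in H^2).
$$
The formal adjoint $\ev_y^*$ sends $[\mu^{-1}]$ to $\overline{j(\mu,y)}^{\,-1}S(\cdot,\mu y)$. Applying $\ev_x$, substituting $\lambda=\mu\nu$ and using \eqref{szego}, we get $\sum_\nu j(\nu,x)^{-1}S(\nu x,y)[\nu^{-1}\mu^{-1}]$. Thus
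\begin{equation}\label{gram}
\ev_x\ev_y^*=P(x,y)
\end{equation}
on finitely supported vectors. Since $P(x,x)$ is bounded, $\ev_x:H^2\ra\ell^2(\Lambda)$ is bounded and \eqref{gram} holds on $\ell^2(\Lambda)$.

\begin{lem}\label{lemblaschke}
Let $z$ be a regular value of $\varphi$ and let $x_1,x_2$ represent the two $\Lambda$-orbits in $\varphi^{-1}(z)$. Then $\varphi_z:=(\varphi-z)/(1-\bar z\varphi)$ is a Blaschke product, and the matrix
$$
G(x_1,x_2):=\big(P(x_i,x_k)\big)_{i,k=1,2}
$$
is positive and invertible.
\end{lem}

\begin{proof}
Let $B$ be the Blaschke product formed with the zeros of the bounded function $\varphi_z$. Then $u=\log|B/\varphi_z|$ is harmonic and $0\le u\le-\log|\varphi_z|$. The zero set is $\Lambda$-invariant, so $|B|$ and $u$ are $\Lambda$-invariant. Since $\Lambda\backslash\DD\ra\DD$ is proper, $u$ tends to $0$ at infinity on $\Lambda\backslash\DD$. By the maximum principle $u=0$, which is the first assertion.

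The function $(1-|x|^2)|\varphi_z'(x)|$ is $\Lambda$-invariant. So it takes at most two values on $\varphi^{-1}(z)$, and these are non-zero. Moreover $|j(\lambda,x)|^{-2}=(1-|\lambda x|^2)/(1-|x|^2)$. It follows from Proposition \ref{interp} that
$$
e:=(\ev_{x_1},\ev_{x_2}):H^2\ra\ell^2(\Lambda)^{\oplus2}
$$
is surjective. Hence $G(x_1,x_2)=ee^*$ is positive and invertible.
\end{proof}

Now fix representatives $y_1,y_2$ of the two orbits in $\varphi^{-1}(0)$, write $G=G(y_1,y_2)$ and define a row vector over $\cA$ by
$$
t(x):=\big(P(x,y_1),\,P(x,y_2)\big)\,G^{-1/2}.
$$

\begin{prop}\label{propframe}
The function $t$ is tame on compact subsets of $\DD$, with approximants holomorphic on $\DD$, and
\begin{equation}\label{key}
t(x)t(y)^*=\big(1-\varphi(x)\overline{\varphi(y)}\big)P(x,y).
\end{equation}
\end{prop}

\begin{proof}
The first statement follows from Lemmas \ref{lemtame}, \ref{lemconv} and \ref{lemblaschke}. Let $e=(\ev_{y_1},\ev_{y_2})$ and let $M$ be multiplication by $\varphi$ on $H^2$. Since $\varphi$ is a Blaschke product with simple zeros, $M$ is an isometry with image $\ker e$. So $e^*G^{-1}e$ and $1-MM^*$ are both equal to the orthogonal projection onto $(\ker e)^\perp$. By \eqref{gram}, $t(x)=\ev_xe^*G^{-1/2}$, and therefore
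$$
t(x)t(y)^*=\ev_x(1-MM^*)\ev_y^*.
$$
As $\varphi$ is $\Lambda$-invariant, $\ev_xM=\varphi(x)\ev_x$. This gives \eqref{key}.
\end{proof}

We restate this in terms of transition matrices for the bundles $f_*E_\rho$. Cover $Y_0$ by finitely many small discs $U_\alpha$, each with a coordinate $z_\alpha$ given by a lifting to $\DD$. We arrange that each branch point is the centre of one disc and lies in the closure of no other. All the data below extend to neighbourhoods of the closed discs.

If $U_\alpha$ contains no branch point, lift the two sheets over it to holomorphic maps $x_1^\alpha,x_2^\alpha:U_\alpha\ra\DD$ with $\varphi(x_i^\alpha)=z_\alpha$. For a holomorphic function $s$ defined on their images, let $\tau_\alpha(s)$ be the column with entries $s(x_1^\alpha)$, $s(x_2^\alpha)$. If $U_\alpha$ contains a branch point $p$, then $f^{-1}(U_\alpha)$ is a disc with coordinate $w=(z_\alpha-z_\alpha(p))^{1/2}$. Lift it by a map $x^\alpha(w)$ with $\varphi(x^\alpha)=z_\alpha$, write $s(x^\alpha(w))=s_1(z_\alpha)+ws_2(z_\alpha)$ and let $\tau_\alpha(s)$ be the column with entries $s_1,s_2$. Locally away from $p$, let $x_1^\alpha,x_2^\alpha$ denote $x^\alpha(\pm w)$. In both cases, away from the branch points,
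$$
\tau_\alpha(s)=M_\alpha\begin{pmatrix}s(x_1^\alpha)\\s(x_2^\alpha)\end{pmatrix}
$$
with $M_\alpha$ an invertible matrix of holomorphic functions. For every $\rho$, the map $\tau_\alpha$ is a trivialization of $f_*E_\rho$ over $U_\alpha$.

Let $\alpha\ne\beta$. Near a point of $\overline U_\alpha\cap\overline U_\beta$ we can number the sheets so that $x_i^\alpha=\gamma_ix_i^\beta$ with $\gamma_i\in\Gamma$. Both $f_*\gamma_1$ and $f_*\gamma_2$ take $z_\beta$ to $z_\alpha$, so they are equal. The transition matrix of $f_*E_\rho$ is $\rho(g_{\alpha\beta})$, where
$$
g_{\alpha\beta}:=M_\alpha\diag\big(j(\gamma_1,x_1^\beta)\gamma_1,\ j(\gamma_2,x_2^\beta)\gamma_2\big)M_\beta^{-1}
$$
is a matrix over $\CC[\Gamma]$ independent of $\rho$. By compactness, $g_{\alpha\beta}$ has radius $\le A$, and $\|\rho(g_{\alpha\beta})\|\le A$ for every unitary representation $\rho$, including the regular one.

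\begin{cor}\label{corframe}
The $2\times2$ matrix $T_\alpha:=\tau_\alpha(t)$ is tame on $\overline U_\alpha$ with holomorphic approximants. On $\overline U_\alpha\cap\overline U_\beta$, for $\alpha\ne\beta$, it has a tame right inverse $R_\alpha$ and satisfies
\begin{equation}\label{glue}
T_\alpha T_\alpha^*=\left|\frac{dz_\alpha}{dz_\beta}\right|g_{\alpha\beta}T_\beta T_\beta^*g_{\alpha\beta}^*.
\end{equation}
\end{cor}

\begin{proof}
By the maximum principle, $\tau_\alpha$ is continuous for uniform convergence. So we get approximants for $T_\alpha$ by applying $\tau_\alpha$ to those of $t$. Away from the branch points, \eqref{key} gives
$$
T_\alpha T_\alpha^*=(1-|z_\alpha|^2)\,M_\alpha G(x_1^\alpha,x_2^\alpha)M_\alpha^*.
$$
Now \eqref{glue} follows from \eqref{equiv} and $1-|z_\alpha|^2=|dz_\alpha/dz_\beta|(1-|z_\beta|^2)$. By Lemma \ref{lemblaschke}, continuity and compactness, $T_\alpha T_\alpha^*\ge c$ on $\overline U_\alpha\cap\overline U_\beta$. Hence $R_\alpha=T_\alpha^*(T_\alpha T_\alpha^*)^{-1}$ is tame there by Lemma \ref{lemtame}.
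\end{proof}

\section{Direct images of unitary bundles}

\begin{theorem}\label{thmdirect}
There are constants $c_1>0$ and $\ell_0$ with the following property. Suppose that $\ell\ge\ell_0$ and that $\rho:\Gamma\ra U(n)$ satisfies $\tr\rho(\gamma)=0$ for all $\gamma\ne1$ with $|\gamma|\le\ell$. Then
$$
\delta(f_*E_\rho)\le ne^{-c_1\ell}.
$$
\end{theorem}

\begin{proof}
No constant in this proof depends on $n$, $\rho$, $\ell$ or the subbundle considered. Write $\|\cdot\|_2$ for the Hilbert-Schmidt norm and $\|\cdot\|_1$ for the trace norm. If $a=\sum a_\gamma\gamma$ is a $2\times2$ matrix of radius $\le\frac\ell2$, the hypothesis on $\rho$ gives
\begin{equation}\label{transfer}
\|\rho(a)\|_2^2=n\sum_\gamma\|a_\gamma\|_2^2\le2n\|a\|^2,\qquad\text{hence}\qquad\|\rho(a)\|_1\le2n\|a\|.
\end{equation}

Put $r=\lfloor\frac\ell5\rfloor$ and let $T_{\alpha,r}$, $R_{\alpha,r}$ be the approximants from Corollary \ref{corframe}. Choose $c>0$ so that, with $\eta:=e^{-cr}$, they all have error at most $A\eta^2$. On $U_\alpha\cap U_\beta$, for $\alpha\ne\beta$, the matrices
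$$
d_{\alpha\beta}:=\left|\frac{dz_\alpha}{dz_\beta}\right|g_{\alpha\beta}T_{\beta,r}T_{\beta,r}^*g_{\alpha\beta}^*-T_{\alpha,r}T_{\alpha,r}^*,\qquad v_\alpha:=1-T_{\alpha,r}R_{\alpha,r}
$$
then have norm at most $A\eta^2$. Their radius is at most $2r+A$, which is $\le\frac\ell2$ if $\ell_0$ is large. So \eqref{transfer} yields
\begin{equation}\label{errors}
\|\rho(d_{\alpha\beta})\|_1\le An\eta^2,\qquad\|\rho(v_\alpha)\|_2^2\le An\eta^4,\qquad\|\rho(R_{\alpha,r})\|_2^2\le An.
\end{equation}

On $U_\alpha$ define $2n\times2n$ matrices
$$
X_\alpha:=\rho(T_{\alpha,r}),\qquad H_\alpha:=X_\alpha X_\alpha^*+\eta.
$$
Thus $X_\alpha$ is holomorphic, $H_\alpha\ge\eta$ and $\|H_\alpha^{-1/2}X_\alpha\|\le1$. Multiplying the identity $1=X_\alpha\rho(R_{\alpha,r})+\rho(v_\alpha)$ by $\eta^{1/2}H_\alpha^{-1/2}$, we find
$$
\|\eta^{1/2}H_\alpha^{-1/2}\|_2\le\eta^{1/2}\|\rho(R_{\alpha,r})\|_2+\|\rho(v_\alpha)\|_2.
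$$
By \eqref{errors}, it follows that on $U_\alpha\cap U_\beta$
\begin{equation}\label{small}
\eta\tr H_\alpha^{-1}\le An\eta.
\end{equation}

Now let $W$ be a subbundle of $f_*E_\rho$ whose quotient $Q$ has rank $q>0$. Trivialize $Q$ over each $U_\alpha$, with transition matrices $q_{\alpha\beta}$. The quotient map is given by surjective holomorphic $q\times2n$ matrices $\pi_\alpha$ with $\pi_\alpha\rho(g_{\alpha\beta})=q_{\alpha\beta}\pi_\beta$. Put
$$
\psi_\alpha:=\log\det(\pi_\alpha H_\alpha\pi_\alpha^*).
$$
By the Cauchy-Binet formula, the determinant is the sum of the squared absolute values of the maximal minors of the holomorphic matrix $(\pi_\alpha X_\alpha,\ \eta^{1/2}\pi_\alpha)$. Hence $\psi_\alpha$ is smooth and subharmonic.

The line bundle $L:=(\det Q)^2\otimes K^{-q}$ on $Y_0$ has degree $2\chi(Q)$ and transition functions $l_{\alpha\beta}=(\det q_{\alpha\beta})^2(dz_\alpha/dz_\beta)^q$. The functions
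$$
e_{\alpha\beta}:=\psi_\beta-\psi_\alpha+\log|l_{\alpha\beta}|
$$
form an additive cocycle. We claim that
\begin{equation}\label{claim}
|e_{\alpha\beta}|\le An\eta.
\end{equation}
Since $e_{\beta\alpha}=-e_{\alpha\beta}$, it suffices to bound $e_{\alpha\beta}$ from above for $\alpha\neq\beta$. Put
$$
H':=\left|\frac{dz_\alpha}{dz_\beta}\right|\rho(g_{\alpha\beta})H_\beta\,\rho(g_{\alpha\beta})^*,\qquad J:=\pi_\alpha^*(\pi_\alpha H_\alpha\pi_\alpha^*)^{-1}\pi_\alpha.
$$
Then $H'-H_\alpha\le\rho(d_{\alpha\beta})+A\eta$. Also $H_\alpha^{1/2}JH_\alpha^{1/2}$ is an orthogonal projection, so $0\le J\le H_\alpha^{-1}\le\eta^{-1}$. By concavity of $\log\det$,
\begin{eqnarray*}
e_{\alpha\beta}&=&\log\det(\pi_\alpha H'\pi_\alpha^*)-\log\det(\pi_\alpha H_\alpha\pi_\alpha^*)\\
&\le&\tr\big(J(H'-H_\alpha)\big)\\
&\le&\eta^{-1}\|\rho(d_{\alpha\beta})\|_1+A\eta\tr H_\alpha^{-1}.
\end{eqnarray*}
So \eqref{claim} follows from \eqref{errors} and \eqref{small}.

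Let $(\theta_\alpha)$ be a fixed smooth partition of unity subordinate to $(U_\alpha)$ and put $e_\alpha=\sum_\beta\theta_\beta e_{\alpha\beta}$. Then $e_\alpha-e_\beta=e_{\alpha\beta}$ and $|e_\alpha|\le An\eta$. Hence $(\psi_\alpha+e_\alpha)-(\psi_\beta+e_\beta)=\log|l_{\alpha\beta}|$, so that $|s_\alpha|\exp(-\psi_\alpha-e_\alpha)$ defines a Hermitian norm on local sections $(s_\alpha)$ of $L$. Using the subharmonicity of $\psi_\alpha$ and integrating by parts, we obtain
$$
2\chi(Q)=\sum_\alpha\int\theta_\alpha\,\frac i\pi\partial\bar\partial(\psi_\alpha+e_\alpha)\ge\sum_\alpha\int e_\alpha\,\frac i\pi\partial\bar\partial\theta_\alpha\ge-An\eta.
$$
Since $\chi(f_*E_\rho)=0$, this says that $\chi(W)\le Ane^{-c\lfloor\ell/5\rfloor}$. Taking $c_1=\frac c{10}$ and $\ell_0$ large gives the result.
\end{proof}

\section{Some coverings of a very general curve}

\begin{lem}\label{lemgirth}
For every $\ell\ge1$ there is a normal subgroup $\Gamma_\ell\subset\Gamma$ of index at most $e^{A\ell}$ which contains no $\gamma\ne1$ with $|\gamma|\le\ell$.
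\end{lem}

\begin{proof}
As an abstract group, $\Gamma$ is a subgroup of the fundamental group of a surface of genus 2. This in turn has index 4 in the reflection group of a right-angled hexagon, whose Tits representation is faithful and integral. So $\Gamma$ embeds in $GL(6,\ZZ)$. If $|\gamma|\le\ell$, then $\gamma$ has word length at most $A\ell$, and the entries of the integer matrix $\gamma-1$ are less than $e^{A\ell}$ in absolute value. Take for $\Gamma_\ell$ the kernel of reduction modulo $\lceil e^{A\ell}\rceil$.
\end{proof}

\begin{theorem}\label{thmcover}
There is an absolute constant $A_0$ such that, for every $0<\epsilon\le\frac12$, there exists a positive integer $N\le\epsilon^{-A_0}$ with the following property. For every positive integer $m\equiv1\bmod N$, a very general curve $Y$ of genus $m+1$ has a covering $F:C\ra Y$ of degree $2N$, with $C$ of genus $g=4Nm+1$, such that
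\begin{equation}\label{almost}
\delta(F_*E)\le\epsilon\,(g-1)\rk E
\end{equation}
for every semistable bundle $E$ of slope $g-1$ on $C$.
\end{theorem}

\begin{proof}
Take $\ell=\max\{1,\ell_0,c_1^{-1}\log\epsilon^{-1}\}$ and let $N$ be the index of $\Gamma_\ell$. Since $\epsilon\le\frac12$, Lemma \ref{lemgirth} gives $N\le\epsilon^{-A_0}$ for an absolute constant $A_0$.

We first construct the covering for one particular $Y$. Choose a surjection $\Pi\ra\ZZ/m\ZZ$ and let $Y\ra Y_0$ be the corresponding \'etale covering, so that $Y$ has genus $m+1$. The image of $\Gamma_\ell$ in $\ZZ/m\ZZ$ has index dividing both $N$ and $m$, so it is the whole group. Hence
$$
C:=(\Gamma_\ell\backslash\DD)\times_{Y_0}Y
$$
is connected. It is \'etale of degree $Nm$ over $C_0$, so it has genus $g=4Nm+1$, and $C=\Gamma'\backslash\DD$ with $\Gamma'\subset\Gamma_\ell$. The projection $F:C\ra Y$ has degree $2N$.

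By subadditivity of $\delta$, it is enough to prove \eqref{almost} for stable $E$. By the theorem of Narasimhan and Seshadri \cite{ns}, $E$ is the tensor product of the pull-back of $\kappa$ with the flat bundle of a unitary representation of $\Gamma'$. Its direct image on $C_0$ is therefore $E_\rho$, where $\rho$ is the induced representation of $\Gamma$, of dimension $Nm\rk E$. All conjugates of $\Gamma'$ lie in $\Gamma_\ell$, so the character of $\rho$ vanishes outside $\Gamma_\ell$. The direct image of $F_*E$ on $Y_0$ is $f_*E_\rho$, and Theorem \ref{thmdirect} gives
$$
\delta(F_*E)\le\delta(f_*E_\rho)\le e^{-c_1\ell}Nm\rk E\le\epsilon\,(g-1)\rk E.
$$

By Riemann's existence theorem, the Hurwitz stack of coverings with the same ramification type as $F$ is \'etale over the stack of curves of genus $m+1$ with a reduced divisor of degree equal to the number of branch points. So $F$ belongs to a family of coverings $F_s:C_s\ra Y_s$ over an irreducible variety $S$ such that $s\mapsto Y_s$ dominates $\cM_{m+1}$. For each pair $(n,k)$ with $k>\epsilon(g-1)n$, the closed subset of $S$ given by Lemma \ref{lemclosed}(ii) does not contain $F$. It therefore meets the general fibre of $S\ra\cM_{m+1}$ in a subset of smaller dimension. A very general fibre is not covered by these countably many subsets, which completes the proof.
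\end{proof}

\begin{cor}\label{correc}
With $\epsilon$, $N$ and $m$ as in Theorem \ref{thmcover},
$$
b(4Nm+1)\le2N\,b(m+1)+4Nm\,\epsilon.
$$
\end{cor}

\begin{proof}
Take $F:C\ra Y$ as in the theorem, with $b(Y)=b(m+1)$. For $E$ semistable of slope $g-1$ on $C$, we have $h^0(E)=h^0(F_*E)$. Apply Lemma \ref{lemred} to $F_*E$ and use \eqref{almost} and $b(g)\le b(C)$.
\end{proof}

\begin{rem}\label{remsharp}
{\rm Theorem \ref{thmcover} is best possible apart from the value of $A_0$. In fact, let $F$ be any covering with the stated degree and genera, and let $M$ be a line bundle of degree $2m$ on $Y$. Then $E=F^*M$ has degree $g-1$ and $M\subset F_*E$ has $\chi(M)=m$. So \eqref{almost} forces $N\ge\frac1{4\epsilon}$.}
\end{rem}

\section{Brill-Noether loci in $M(n,d)$}

\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property. If $C$ is a very general curve of genus $g\ge2$, then every semistable bundle $E$ on $C$, of any rank $n$ and degree $d$, satisfies
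$$
h^0(E)\le\max\{0,\,d-n(g-1)\}+ng\,e^{-c\sqrt{\log g}}.
$$
\end{theorem}

\begin{proof}
By Lemma \ref{lemred}, we have to show that $b(g)\le ge^{-c\sqrt{\log g}}$. For a positive integer $x$ put $u(x)=b(x+1)/x$. By \eqref{clifford}, $u(x)\le\frac32$.

Let $s$ be a positive integer, put $\epsilon=2^{-s}$ and let $N\le2^{A_0s}$ be given by Theorem \ref{thmcover}. Suppose that $x\ge8N^2/\epsilon$, and let $m$ be the largest integer with $m\equiv1\bmod N$ and $4Nm\le x$. Then $x-4Nm<4N^2$, and hence $m\ge\frac x{8N}$. By Lemma \ref{lemstep} and Corollary \ref{correc},
$$
b(x+1)\le8N^2+2Nm\,u(m)+4Nm\,\epsilon\le\frac x2\,u(m)+2\epsilon x.
$$
Thus
\begin{equation}\label{rec}
u(x)\le\tfrac12u(m)+2\epsilon\qquad\text{for some }m\ge\frac x{8N}.
\end{equation}
If $x\ge(8N)^s\cdot8N^2/\epsilon$, we can apply \eqref{rec} $s$ times in succession and get
$$
u(x)\le\tfrac32\cdot2^{-s}+4\epsilon\le6\cdot2^{-s}.
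$$
The condition on $x$ holds when $x\ge2^{A_1s^2}$, where $A_1=3A_0+7$. For large $g$ we take $x=g-1$ and $s=\lfloor(A_1^{-1}\log_2x)^{1/2}\rfloor$. This proves $b(g)\le ge^{-c\sqrt{\log g}}$ for some $c>0$ and all sufficiently large $g$. Since $b(g)\le\frac34g$ by \eqref{clifford}, the remaining genera are covered by decreasing $c$.
\end{proof}

\begin{cor}\label{corempty}
If $k>\max\{0,d-n(g-1)\}+ng\,e^{-c\sqrt{\log g}}$, then $B(n,d,k)=\emptyset$ for all curves in a dense Zariski open subset of $\cM_g$.
\end{cor}

\begin{proof}
The curves with $B(n,d,k)\ne\emptyset$ form a constructible set, which by Theorem \ref{main} contains no very general curve.
\end{proof}

For rational $\mu$, let $\Phi_g(\mu)$ be the supremum of $h^0(E)/\rk E$ over the stable bundles of slope $\mu$ on a very general curve of genus $g$. Its graph is the upper boundary of the Brill-Noether map.

\begin{cor}\label{cormap}
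As $g\ra\infty$,
$$
\frac{\Phi_g(x(g-1))}{g-1}\longrightarrow\max\{0,\,x-1\}
$$
uniformly for rational $x$. The same holds with semistable in place of stable bundles.
\end{cor}

\begin{proof}
Stable bundles of every slope exist, so Riemann-Roch gives the lower bound. The upper bound is Theorem \ref{main}.
\end{proof}

\begin{rem}\label{remlimit}
{\rm We now have
$$
\lfloor\sqrt g\rfloor\le b(g)\le g\,e^{-c\sqrt{\log g}},
$$
and we do not know the true order of $b(g)$. The square root in the exponent is the limit of the present method. To make $b(g)/g$ smaller than $\epsilon$, we use about $\log\epsilon^{-1}$ coverings, and by Remark \ref{remsharp} a fixed proportion of them must have degree at least a power of $\epsilon^{-1}$. We have made no attempt to estimate $c$.}
\end{rem}

\end{document}
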